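\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathcal{I}_{\lambda}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Ql}{Q_{\frac{1}{\lambda(t)}}}
\newcommand{\one}{\mathbf{1}}
\title[The full range of soliton length scales]{The full range of soliton length scales for the energy critical wave maps equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35L71, 35B44}
\begin{document}

\begin{abstract}
We determine which length scales $\lambda(t)$ the soliton of a global, 1-equivariant wave map from $\R^{2+1}$ to $\mathbb{S}^{2}$ can have, among smooth functions with eventually monotone second derivative. Such a function occurs if and only if
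$$\int^{\infty}\frac{\lambda(t)^{2}}{t^{3}}\,dt<\infty .$$
Thus $t^{\nu}$ occurs for every $\nu<1$, infinite time blow-up can be arbitrarily fast, and $t/\log^{\beta}(t)$ occurs exactly when $\beta>\frac12$. Necessity holds for all finite energy solutions, without monotonicity. For sufficiency, monotonicity can be replaced by a weighted $L^{2}$ bound on $\lambda''$. The solutions are smooth, and their polar angle satisfies $\partial_{r}u(t,0)=2/\lambda(t)$ exactly. We also prove the corresponding criterion for finite time blow-up.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
A 1-equivariant map from $\R^{2+1}$ to $\mathbb{S}^{2}$ is determined by its polar angle $u(t,r)$, through
$$\Phi_{u}(t,r,\vartheta)=(\cos(\vartheta)\sin(u),\sin(\vartheta)\sin(u),\cos(u)).$$
It is a wave map when
\begin{equation}\label{wm}
-\partial_{tt}u+\partial_{rr}u+\frac1r\partial_{r}u=\frac{\sin(2u)}{2r^{2}} .
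\end{equation}
By a finite energy solution we mean a distributional solution with $\nabla_{t,x}\Phi_{u}\in C^{0}_{t}L^{2}(\R^{2})$, and we call it smooth if $\Phi_{u}$ is smooth. The energy is
$$E_{\mathrm{WM}}(u,\dot u)=\pi\int_{0}^{\infty}\Big(\dot u^{2}+(\partial_{r}u)^{2}+\frac{\sin^{2}(u)}{r^{2}}\Big)r\,dr ,$$
and its minimizers in topological degree one are the solitons $Q_{\lambda}(r)=2\arctan(\lambda r)$. Radiation is described by the linear equation
\begin{equation}\label{lin}
\Box_{1}v:=-\partial_{tt}v+\partial_{rr}v+\frac1r\partial_{r}v-\frac{v}{r^{2}}=0,
\end{equation}
whose energy is
$$E(v,\dot v)=\pi\int_{0}^{\infty}\Big(\dot v^{2}+(\partial_{r}v)^{2}+\frac{v^{2}}{r^{2}}\Big)r\,dr .$$

We say that a finite energy solution $u$, defined for $t\geq T_{0}$, \emph{has length scale} $\lambda$ if $\lambda$ is positive and continuous, $\lambda(t)=o(t)$, and
\begin{equation}\label{decomp}
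u=\Ql+v+v_{e},\qquad \lim_{t\to\infty}E\big(v_{e},\partial_{t}(u-v)\big)=0,
\end{equation}
where $v$ is a finite energy solution to \eqref{lin}. By \cite{ckls}, every global degree one solution with energy less than $3E_{\mathrm{WM}}(Q_{1},0)$ has a length scale. The question is which functions $\lambda$ arise.

The first examples with $\lambda(t)\to0$ are due to Pillai \cite{p1}. For $b>0$, he realized, up to a factor $1+o(1)$, every $\lambda$ comparable to $\log^{-b}(t)$ with $|\lambda^{(k)}(t)|\leq C_{k}t^{-k}\log^{-b-1}(t)$ for $k\geq1$. In \cite{p2}, he realized every $\lambda$ with
$$-C_{l}\leq\frac{t\lambda'(t)}{\lambda(t)}\leq C_{u},\qquad |\lambda^{(k)}(t)|\leq\frac{C_{k}\lambda(t)}{t^{k}},\quad k\geq2,$$
provided that $C_{l},C_{u},C_{2}$ are small. One of the constraints is $C_{u}+\frac15C_{l}<\frac1{30}$, so the powers $t^{\nu}$ obtained there lie within $-\frac16<\nu<\frac1{30}$. To our knowledge this is the largest class previously constructed, and $\lambda(t)=o(t)$ is the only general restriction previously proved.

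For a smooth positive function $\lambda$ on an interval $J\subset(0,\infty)$, define the scale invariant quantity
$$\I(J)=\int_{J}\left(t\,\lambda''(t)^{2}\log^{2}\Big(2+\frac{t}{\lambda(t)}\Big)+\frac{\lambda(t)^{2}}{t^{3}}\right)dt .$$

\begin{theorem}\label{main}
Let $\lambda\in C^{\infty}([1,\infty))$ be positive, with $\I([1,\infty))<\infty$. Then there exist $T_{0}$ and a smooth finite energy solution $u$ to \eqref{wm} for $t\geq T_{0}$ which has length scale $\lambda$. The radiation $v$ is smooth, and
$$\partial_{r}u(t,0)=\frac{2}{\lambda(t)},\qquad t\geq T_{0}.$$
Suppose also that, for large $t$, we have $\I([t,\infty))\leq\gamma(t)$, where $t^{p_{1}}\gamma(t)$ is non-increasing and $t^{p_{2}}\gamma(t)$ is non-decreasing for some $0<p_{1}\leq p_{2}<3$. Then $u$ can be chosen so that
\begin{equation}\label{rate}
E\big(v_{e},\partial_{t}(u-v)\big)\leq C\gamma(t),\qquad t\geq T_{0}.
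\end{equation}
\end{theorem}

The second term in $\I$ reflects a true obstruction.

\begin{theorem}\label{obstruction}
If a finite energy solution to \eqref{wm} on $[T_{0},\infty)$ has length scale $\lambda$, then
$$\sum_{2^{n}\geq \max(T_{0},1)}\ \sup_{2^{n}\leq t\leq2^{n+1}}\frac{\lambda(t)^{2}}{t^{2}}<\infty .$$
\end{theorem}

\begin{corollary}\label{iff}
Let $\lambda\in C^{\infty}([1,\infty))$ be positive, with $\lambda''$ monotone for large $t$. There is a finite energy solution to \eqref{wm} with length scale $\lambda$ if and only if $\int_{1}^{\infty}\lambda(t)^{2}t^{-3}dt<\infty$.
\end{corollary}

The proofs also apply to finite time blow-up. We say that a finite energy solution on $(0,T_{0}]$ \emph{blows up at $t=0$ with length scale} $\lambda$ if $\lambda$ is positive and continuous, $\lambda(t)=o(t)$ as $t\to0$, and
$$\lim_{t\to0}E\big(u-\Ql-u_{0}^{*},\,\partial_{t}u-u_{1}^{*}\big)=0$$
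for some pair with $E(u_{0}^{*},u_{1}^{*})<\infty$.

\begin{theorem}\label{finite}
(a) If $\lambda\in C^{\infty}((0,1])$ is positive and $\I((0,1])<\infty$, then some finite energy solution blows up at $t=0$ with length scale $\lambda$. It is smooth for $r<t$, and $\partial_{r}u(t,0)=2/\lambda(t)$.

(b) If a finite energy solution blows up at $t=0$ with length scale $\lambda$, then $\int_{0}^{T_{0}}\lambda(t)^{2}t^{-3}dt<\infty$.

(c) A positive $\lambda\in C^{\infty}((0,1])$ with $\lambda''$ monotone near $0$ occurs in this way if and only if $\int_{0}^{1}\lambda(t)^{2}t^{-3}dt<\infty$.
\end{theorem}

\noindent\emph{Remark} 1. Theorem \ref{main} contains the main theorems of \cite{p1} and \cite{p2}, including their error bounds. Take $\gamma(t)=Ct^{-2}\log^{-2b}(t)$ and $\gamma(t)=Ct^{2C_{u}-2}\log^{2}(t)$, respectively. It also allows rapid oscillation, as in $\lambda(t)=t^{-2}(2+\sin(t))$.

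\medskip\noindent\emph{Remark} 2. By Corollary \ref{iff}, $t^{\nu}$ occurs exactly when $\nu<1$, and $t/\log^{\beta}(t)$ occurs exactly when $\beta>\frac12$. The rates $e^{-t}$ and $e^{-e^{t}}$ occur as well. In fact there is no universal bound on the speed of infinite time blow-up. Given any positive continuous $\lambda_{1}$, the corollary applies to $\lambda(t)=\int_{t}^{\infty}(s-t)^{2}\varphi(s)ds$, where $\varphi$ is smooth and $0<\varphi(s)\leq\frac12e^{-s}\min_{[1,s]}\lambda_{1}$, and this $\lambda$ is at most $\lambda_{1}$. In finite time, $e^{-1/t}$ occurs, and $t/|\log(t)|^{\beta}$ occurs exactly when $\beta>\frac12$.

\medskip\noindent\emph{Remark} 3. By \eqref{Uenergy} and \eqref{wenergy} below, the energy of our solutions can be taken arbitrarily close to $E_{\mathrm{WM}}(Q_{1},0)$. We make no claim about their stability. Without a monotonicity assumption, we do not claim that $\I([1,\infty))<\infty$ is necessary.

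\medskip
We now place these results among earlier work. Soliton resolution for \eqref{wm} at all energies was proved in \cite{dkmm}, and in all equivariance classes in \cite{jl}. Solutions whose length scale stays between two positive constants were constructed in \cite{bkt}. For the quintic wave equation in $\R^{1+3}$, global solutions with small power rates were found in \cite{dk}.

Finite time blow-up for \eqref{wm} with $\lambda(t)=t^{1+\nu}$ was obtained in \cite{kst} for $\nu>\frac12$, and in \cite{gk} for $\nu>0$. A stable blow-up regime was found in \cite{rr}, after the work \cite{rs} on higher equivariance classes, and its rate was sharpened in \cite{kim}. Further rates appear in \cite{jeong} and \cite{jlr}. The latter prescribes the radiation and deduces the rate, while we prescribe the rate and obtain the radiation. In higher equivariance classes, bubble towers were constructed in \cite{kp} and \cite{hk}, and blow-up with smooth radiation was excluded in \cite{jyz}.

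Our construction evolves the equation in $r$ rather than in $t$. Exchanging space and time is classical for one-dimensional waves, notably in control theory, where it is used to prescribe a boundary trace; see \cite{sz}. From \cite{p1,p2} we borrow the idea of taking the radiation to be odd in time. The expressions $\lambda''\log(t/\lambda)$ and $(\lambda')^{2}/\lambda$, which measure our error term, already appear in the matching formula of \cite{p2}. Theorem \ref{obstruction} is a quantitative form of the decay of energy at the self-similar scale, which goes back to \cite{stz} and \cite{ctz}. Other tools are credited where they are used.

\section{Notation}
We write $\|w\|_{\dot H^{1}_{e}}^{2}=\|\partial_{r}w\|_{L^{2}(rdr)}^{2}+\|w/r\|_{L^{2}(rdr)}^{2}$, and recall that
\begin{equation}\label{sob}
\|w\|_{L^{\infty}}^{2}\leq2\|\partial_{r}w\|_{L^{2}(rdr)}\|w/r\|_{L^{2}(rdr)} .
\end{equation}
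Subscripts $t,r$ denote derivatives. We fix a smooth $\chi:\R\to[0,1]$, equal to $1$ on $(-\infty,\frac14]$ and to $0$ on $[\frac12,\infty)$. Given $\lambda$, we set
$$L(t)=\log\Big(2+\frac{t}{\lambda(t)}\Big),\qquad m(t)=|\lambda''(t)|L(t)+\frac{\lambda'(t)^{2}}{\lambda(t)}+\frac{\lambda(t)}{t^{2}} .$$
Note that $|\lambda'|/t\leq m$. We use two results from the literature.

First, let $M$ be the uncentered Hardy--Littlewood maximal operator on $\R$. If $1<q<2$ and $0\leq f\in L^{2}(\R)$, then $g=(M(f^{q}))^{1/q}$ satisfies
\begin{equation}\label{A1}
f\leq Mf\leq g\quad\text{and}\quad Mg\leq C_{q}\,g\quad\text{a.e.},\qquad \|g\|_{L^{2}}\leq C_{q}\|f\|_{L^{2}} .
\end{equation}
The bound on $Mg$ is the theorem of Coifman and Rochberg \cite{cr}. The last bound is the maximal theorem in $L^{2/q}$.

Second, we use Friedlander's radiation fields, in the form of \cite[Theorem 2.1]{dkm} applied to the radial free wave $v/r$ on $\R^{1+4}$. There is a bijection between finite energy solutions $v$ to \eqref{lin} and functions $\Psi\in L^{2}(\R)$, characterized by
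\begin{equation}\label{rad}
\lim_{t\to\infty}\int_{0}^{\infty}\Big(\big(r^{1/2}v_{t}+\tfrac12\Psi(t-r)\big)^{2}+\big(r^{1/2}v_{r}-\tfrac12\Psi(t-r)\big)^{2}+\frac{v^{2}}{r}\Big)dr=0 .
\end{equation}

\section{Overview of the proof}
\noindent\textbf{Part 1: Constructing the solution.} The length scale can be imposed as a datum on the axis: $u=\Ql+O(r^{3})$ as $r\to0$. We take a truncated soliton $U$ as ansatz, and solve for $w=u-U$ outwards from $r=0$. No modulation equation or spectral theory is needed. The main point is to show that $w$ has finite energy.

The value $w(t,r)$ depends only on $\lambda$ restricted to $[t-r,t+r]$. Using the Riemann function of $\Box_{1}$, we bound it by the integral over this interval of a majorant $g\in L^{2}$ of $t^{1/2}m(t)$. The potential of the soliton is not small, but it acts as a Volterra operator in $r$, and a bounded exponential weight absorbs it. This requires only that $\lambda'$ be small, so $\lambda$ may change by an arbitrarily large factor on a dyadic time interval. Integration along characteristics then gives the energy bound and the radiation field.

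\medskip\noindent\textbf{Part 2: The obstruction.} Three identities on the line $r=\frac{99}{100}t$ show that the energy of any solution along this line is finite. A monotonicity formula in $r$ carries this information towards the axis. It shows that the energy on the part of the line where $t$ is comparable to $\tau$ controls $\lambda(\tau)^{2}/\tau^{2}$.

\section{Construction of the ansatz}
\subsection{Estimates on $\lambda$}
\begin{lemma}\label{lamlem}
If $\lambda$ is smooth and positive on $J_{\tau}=[\frac\tau2,4\tau]$, then
\begin{equation}\label{lamloc}
\sup_{[\tau,2\tau]}\Big(\frac{\lambda^{2}}{t^{2}}+(\lambda')^{2}\Big)+\int_{\tau}^{2\tau}\Big(t\,m^{2}+\big|\big((\lambda')^{2}L\big)'\big|\Big)dt\leq C\,\I(J_{\tau}).
\end{equation}
If $\I([1,\infty))<\infty$, then, for $t\geq2$,
\begin{equation}\label{lamglob}
\frac{\lambda(t)^{2}}{t^{2}}+\lambda'(t)^{2}L(t)+\int_{t}^{\infty}s\,m(s)^{2}ds\leq C\,\I([\tfrac t2,\infty)).
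\end{equation}
\end{lemma}
\begin{proof}
By scaling, take $\tau=1$. Since $L\geq\log(2)$, Sobolev embedding gives $\|\lambda\|_{C^{1}(J_{1})}^{2}\leq C\I(J_{1})$. Let $\varphi$ be a cutoff supported in $J_{1}$ and equal to $1$ on $[1,2]$. Integrating by parts,
$$\int\frac{\varphi^{4}(\lambda')^{4}}{\lambda^{2}}=\int\frac{(\varphi^{4}(\lambda')^{3})'}{\lambda}\leq\Big\|\frac{\varphi^{2}(\lambda')^{2}}{\lambda}\Big\|_{L^{2}}\big\|3\varphi^{2}\lambda''+4\varphi\varphi'\lambda'\big\|_{L^{2}} .$$
Hence $\int_{1}^{2}m^{2}\leq C\I(J_{1})$. Also, $|L'|\leq\frac1t+\frac{|\lambda'|}{\lambda}$, so $|((\lambda')^{2}L)'|\leq C|\lambda'|m$. This proves \eqref{lamloc}.

Summing \eqref{lamloc} over $\tau=2^{j}t$, $j\geq0$, gives \eqref{lamglob}, once we know that $\liminf_{t\to\infty}(\lambda')^{2}L=0$. This holds because $(\lambda')^{2}L\leq(\lambda')^{2}+tm$, while $\lambda'\to0$ and $\int^{\infty}(tm)^{2}\frac{dt}{t}<\infty$.
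\end{proof}

\subsection{The ansatz and its error term}
Let $\theta=\pi-\Ql=2\arctan(\lambda(t)/r)$, and define
$$U=\pi-\chi\Big(\frac rt\Big)\theta,\qquad F=U_{tt}-U_{rr}-\frac{U_{r}}{r}+\frac{\sin(2U)}{2r^{2}} .$$
For $r\geq\frac t2$, we have $U=\pi$ and $F=0$.

\begin{lemma}\label{ansatz}
At any time with $\lambda(t)\leq\frac t4$, we have
\begin{gather}
\int_{0}^{\infty}|F|\,dr+\sup_{r>0}\,r|F|\leq Cm,\qquad\frac{\sin^{2}(U)}{r^{2}}\leq\frac{C\lambda^{2}}{(r^{2}+\lambda^{2})^{2}},\label{Fest}\\
E\big(U-\Ql,\partial_{t}U\big)\leq C\Big(\frac{\lambda^{2}}{t^{2}}+(\lambda')^{2}L\Big).\label{Uenergy}
\end{gather}
\end{lemma}
\begin{proof}
We have $|\partial_{r}^{j}\theta|\leq C\lambda r^{-1-j}$ for $j\leq2$, and
$$\theta_{t}=\frac{2r\lambda'}{r^{2}+\lambda^{2}},\qquad\theta_{tt}=\frac{2r\lambda''}{r^{2}+\lambda^{2}}-\frac{4r\lambda(\lambda')^{2}}{(r^{2}+\lambda^{2})^{2}} .$$
For $r\leq\frac t4$, $F=-\theta_{tt}$. For $\frac t4\leq r\leq\frac t2$, we get $|F|\leq|\theta_{tt}|+C(\lambda t^{-3}+|\lambda'|t^{-2})\leq|\theta_{tt}|+Cm/t$. This gives the bounds on $F$. Next, $\sin(U)=\frac{2r\lambda}{r^{2}+\lambda^{2}}$ for $r\leq\frac t4$, and $|\sin(U)|\leq\frac{2\lambda}{r}$ for $r\geq\frac t4\geq\lambda$. Finally, $U-\Ql=(1-\chi)\theta$ and $\int_{0}^{t/2}\theta_{t}^{2}\,rdr\leq C(\lambda')^{2}L$, which gives \eqref{Uenergy}.
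\end{proof}

The function $u=U+w$ solves \eqref{wm} if and only if $\Box_{1}w=F+N(w)$, where
\begin{equation}\label{Ndef}
N(w)=\frac{\sin(2U+2w)-\sin(2U)-2w}{2r^{2}}=-\frac{2}{r^{2}}\int_{0}^{w}\sin^{2}(U+y)\,dy .
\end{equation}

\section{Solving the final equation}
In this section, $J$ is $[T,\infty)$ or $(0,T]$ for some $T>0$, and $\lambda$ is smooth and positive on an open set containing $J$. Let $\eta:[0,\infty)\to[0,1]$ be measurable, and vanish outside $J$ and near $0$. We solve
\begin{equation}\label{weq}
\Box_{1}w=\eta(t)\big(F+N(w)\big),\qquad t\geq0,\quad r>0,
\end{equation}
with zero data on the axis. Both sides are extended to $t<0$ as odd functions of $t$.

\subsection{The solution operator from the axis}
Let
$$P(\zeta)=\frac1\pi\int_{0}^{\pi}\big(\zeta+\sqrt{\zeta^{2}-1}\cos(\vartheta)\big)^{1/2}d\vartheta,\qquad\zeta\geq1,$$
be the Legendre function of degree $\frac12$. It satisfies $((\zeta^{2}-1)P')'=\frac34P$ and $P(1)=1$. By Jensen's inequality, $0<P\leq\sqrt\zeta$. Integrating the equation then gives $0\leq P'\leq\frac34\zeta^{-1/2}$, so
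\begin{equation}\label{Pholder}
0\leq P(y)-P(x)\leq\tfrac32\sqrt{y-x},\qquad1\leq x\leq y .
\end{equation}
Define
\begin{equation}\label{Kdef}
\K G(t,r)=\frac12\int_{0}^{r}\int_{|t-t'|\leq r-r'}\sqrt{\frac{r'}{r}}\,P(\zeta)\,G(t',r')\,dt'dr',\qquad\zeta=\frac{r^{2}+r'^{2}-(t-t')^{2}}{2rr'} .
\end{equation}
On the domain of integration, $1\leq\zeta\leq r/r'$, so $\sqrt{r'/r}\,P(\zeta)\leq1$.

One computes $\zeta_{r}^{2}-\zeta_{t}^{2}=(\zeta^{2}-1)/r^{2}$ and $\zeta_{rr}-\zeta_{tt}=2\zeta/r^{2}$. Thus $P(\zeta)$ is annihilated by
$$\partial_{rr}-\partial_{tt}-\frac{3}{4r^{2}}=r^{1/2}\,\Box_{1}\,r^{-1/2},$$
and it equals $1$ on the characteristics $|t-t'|=r-r'$. It is therefore the Riemann function of this operator. It follows that $\Box_{1}\K G=G$ in the sense of distributions on $\{r>0\}$, first for $G$ supported away from the axis, and then by approximation for every locally bounded $G$.

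For $t\geq0$, let
$$\Delta(t,r)=\{(t',r'):\ t'\geq0,\ r'>0,\ |t-t'|\leq r-r'\}.$$
On this set, both $t'$ and $t'+r'$ lie in $[t-r,t+r]$, and $\Delta(t',r')\subset\Delta(t,r)$. Oddness in time gives the following gain.

\begin{lemma}\label{kernel}
If $G$ is odd in $t$, then, for $t\geq0$,
$$\sqrt{t+r}\;|\K G(t,r)|\leq4\iint_{\Delta(t,r)}\sqrt{t'+r'}\;|G(t',r')|\,dt'dr' .$$
\end{lemma}
\begin{proof}
Extend $P$ by zero to $\zeta<1$, and let $\zeta_{\pm}=\frac{r^{2}+r'^{2}-(t\pm t')^{2}}{2rr'}$. Then $\K G=\iint_{\Delta}kG$, where
$$k=\tfrac12\sqrt{r'/r}\,\big(P(\zeta_{-})-P(\zeta_{+})\big)\in[0,\tfrac12].$$
If $t\geq2r$, then $t'+r'\geq t-r\geq\frac13(t+r)$, and we are done. If $t\leq2r$, then $\zeta_{-}-\zeta_{+}=\frac{2tt'}{rr'}\leq\frac{4t'}{r'}$. By \eqref{Pholder} with $x=\max(\zeta_{+},1)$, we have $P(\zeta_{-})-P(\zeta_{+})\leq1+3\sqrt{t'/r'}$. So $k\leq2\sqrt{(t'+r')/r}$, and we conclude using $r\geq\frac13(t+r)$.
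\end{proof}

\subsection{The iteration}
Fix $q\in(1,2)$. Constants may depend on $q$ from now on. Let $f\in L^{2}(\R)$ be non-negative and non-zero, with $f\geq\eta\,t^{1/2}m$ on $J$. Let $g$ be as in \eqref{A1}, and put
$$\Gamma(t,r)=\int_{t-r}^{t+r}g(x)\,dx .$$
We redefine $g$ to be $+\infty$ on the null set where \eqref{A1} fails. Then
\begin{equation}\label{Gamma}
\Gamma(t,r)\leq Cr\,g(x)\quad\text{for all }x\in[t-r,t+r],\qquad\Gamma(t,r)\leq C\sqrt r\,\|f\|_{L^{2}} .
\end{equation}

\begin{proposition}\label{fixed}
There exist $\delta,C>0$, depending only on $q$, with the following property. Suppose that
\begin{equation}\label{small}
\sup_{J}\Big(\frac\lambda t+|\lambda'|\Big)+\|f\|_{L^{2}}\leq\delta .
\end{equation}
Then the iterates $w_{0}=0$, $w_{n+1}=\K[\eta(F+N(w_{n}))]$ converge pointwise to a solution of $w=\K[\eta(F+N(w))]$, and
\begin{equation}\label{west}
|w_{n}(t,r)|+|w(t,r)|\leq C\frac{\Gamma(t,r)}{\sqrt{t+r}},\qquad t\geq0,\quad r>0 .
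\end{equation}
The value $w(t,r)$ depends on $\eta$ only through its restriction to $[t-r,t+r]$, and does not depend on $f$.
\end{proposition}
\begin{proof}
Let $\kappa\geq4$ be chosen later, and assume $\kappa\delta\leq1$. For the purpose of defining a weight, set $\lambda=\lambda(T)$ on $(0,\infty)\setminus J$, and extend it continuously to $t=0$. Then $\lambda$ is $\delta$-Lipschitz. Define
$$\omega(t,r)=\exp\Big(\frac{\kappa r^{2}}{r^{2}+\lambda(t)^{2}}\Big)\in[1,e^{\kappa}],\qquad\|w\|_{Z}=\sup_{t\geq0,\,r>0}\frac{\sqrt{t+r}\,|w(t,r)|}{\omega(t,r)\Gamma(t,r)} .$$
Since $x\mapsto(1+x^{2})^{-1}$ is $1$-Lipschitz, we have
\begin{equation}\label{omega}
\omega(t',r)\leq3\,\omega(t,r)\quad\text{if }|t-t'|\leq r,\qquad\qquad\partial_{r}\omega=\frac{2\kappa r\lambda^{2}}{(r^{2}+\lambda^{2})^{2}}\,\omega .
\end{equation}

By \eqref{Fest}, $\int\sqrt{t+r}\,|\eta F|\,dr\leq Cf(t)$. Lemma \ref{kernel} then gives $\|\K[\eta F]\|_{Z}\leq C_{1}$, with $C_{1}$ independent of $\kappa$. If $\|w\|_{Z}\leq2C_{1}$, then $w^{2}\leq Ce^{2\kappa}\delta^{2}\frac{r}{t+r}$ by \eqref{Gamma}. So, for $w,\tilde w$ in this ball, \eqref{Ndef} and \eqref{Fest} give
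$$\eta\,|N(w)-N(\tilde w)|\leq C\Big(\frac{\lambda^{2}}{(r^{2}+\lambda^{2})^{2}}+\frac{e^{2\kappa}\delta^{2}}{r(t+r)}\Big)\frac{\omega\,\Gamma}{\sqrt{t+r}}\,\|w-\tilde w\|_{Z} .$$
We apply Lemma \ref{kernel} to each term. For the first, we use $\Gamma(t',r')\leq Cr'g(t')$ and \eqref{omega}:
$$\iint_{\Delta(t,r)}\frac{\lambda(t')^{2}\,(\omega\Gamma)(t',r')}{(r'^{2}+\lambda(t')^{2})^{2}}\,dt'dr'\leq\frac C\kappa\int_{\max(t-r,0)}^{t+r}g(t')\int_{0}^{r}\partial_{r'}\omega(t',r')\,dr'dt'\leq\frac C\kappa(\omega\Gamma)(t,r).$$
For the second, we use $\Gamma(t',r')\leq Cr'g(x)$ with $x=t'+r'$, and note that $r'\leq x$:
$$\iint_{\Delta(t,r)}\frac{(\omega\Gamma)(t',r')}{r'(t'+r')}\,dt'dr'\leq Ce^{\kappa}\int_{\max(t-r,0)}^{t+r}\frac{g(x)}{x}\int_{0}^{x}dr'\,dx\leq Ce^{\kappa}\,\Gamma(t,r).$$
Thus $w\mapsto\K[\eta(F+N(w))]$ has Lipschitz constant at most $C\kappa^{-1}+Ce^{3\kappa}\delta^{2}$ on the ball. Choose $\kappa$ large, and then $\delta$ small, so that this is at most $\frac12$. Since $N(0)=0$, the map preserves the ball, and the contraction principle gives the convergence and \eqref{west}. The last assertion holds for each $w_{n}$ by induction.
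\end{proof}

\subsection{Regularity}
\begin{lemma}\label{smooth}
Suppose in addition that $\eta$ is smooth. Then $w/r^{3}$ extends to a smooth function on $\R^{2}$ which is even in $r$, and $w$ solves \eqref{weq} classically.
\end{lemma}
\begin{proof}
Extend $U$ to $r<0$ as a smooth odd function of $r$. For $t\geq0$, let
$$\mathcal G(t,r,z)=\frac{\eta\,(F+N(rz))}{r}=\eta(t)\Big(\frac Fr-2\int_{0}^{z}\frac{\sin^{2}(U+ry)}{r^{2}}dy\Big),$$
and let $\mathcal G(-t,r,z)=-\mathcal G(t,r,-z)$. This function is smooth on $\R^{3}$ and even in $r$. Changing variables in \eqref{Kdef}, we see that $z_{n}=w_{n}/r$ satisfies
\begin{equation}\label{zeq}
z_{n+1}(t,r)=r^{2}\int_{0}^{1}\int_{|\sigma|\leq1-\rho}k_{0}(\sigma,\rho)\,\mathcal G\big(t+r\sigma,r\rho,z_{n}(t+r\sigma,r\rho)\big)\,d\sigma d\rho,
\end{equation}
where $k_{0}=\frac12\rho^{3/2}P\big(\frac{1+\rho^{2}-\sigma^{2}}{2\rho}\big)$ is bounded and even in $\sigma$. By induction, this formula extends each $z_{n}$ to a smooth function on $\R^{2}$ which is even in $r$.

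Fix $D=\{|t|+|r|\leq R\}$. We may use \eqref{west} with $f=\eta\,t^{1/2}m$. This $f$ is locally bounded and in $L^{2}$, so $M(f^{q})$ is locally bounded. Since all the $z_{n}$ vanish on a fixed neighborhood of the origin, they are uniformly bounded on $D$.

Suppose that their derivatives of order less than $j$ are uniformly bounded on $D$. Let $y_{n}(x)$ be the maximum of the absolute values of the derivatives of $z_{n}$ of order $j$ on $D\cap\{|r|\leq x\}$. If $(t,r)\in D$, then the points $(t+r\sigma,r\rho)$ in \eqref{zeq} lie in $D$. Differentiating \eqref{zeq} therefore gives
$$y_{n+1}(x)\leq C+Cx^{2}\int_{0}^{1}y_{n}(x\rho)d\rho\leq C'+C'\int_{0}^{x}y_{n},\qquad 0\leq x\leq R,$$
with constants independent of $n$. Hence $y_{n}(x)\leq C'e^{C'x}$. By induction on $j$, the limit $z=w/r$ is smooth, and by \eqref{zeq} so is $z/r^{2}$.
\end{proof}

\section{The energy of the solution, and its decomposition as in Theorem \ref{main}}
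\subsection{Estimates along characteristics}
Let $w$ be as in Lemma \ref{smooth}. Set $\phi=r^{1/2}w$, $\phi_{\pm}=\phi_{r}\pm\phi_{t}$, and
$$H=\phi_{rr}-\phi_{tt}=\tfrac34r^{-3/2}w+r^{1/2}\eta\,(F+N(w)),\qquad t\geq0 .$$
The function $H$ is odd in $t$. Since $\phi_{\pm}$ vanish on the axis,
\begin{equation}\label{char}
\phi_{+}(t,r)=\int_{0}^{r}H(t+r-\rho,\rho)\,d\rho,\qquad\phi_{-}(t,r)=\int_{0}^{r}H(t-r+\rho,\rho)\,d\rho .
\end{equation}
By \eqref{Ndef}, $|N(w)|\leq2|w|/r^{2}$. Hence \eqref{west} and \eqref{Fest} give $|H|\leq C\overline H$, where $\overline H$ is even in $t$ and
$$\overline H(t,r)=\frac{\Gamma(t,r)}{r^{3/2}\sqrt{t+r}}+\frac{f(t)}{\sqrt{rt}}\one_{\{r\leq t/2\}},\qquad t\geq0 .$$

\begin{lemma}\label{energy}
For $x>0$, we have $\int_{0}^{x}\overline H(x-\rho,\rho)d\rho\leq Cg(x)$. The function $h(s)=\int_{0}^{\infty}\overline H(s+\rho,\rho)d\rho$ satisfies $\|h\|_{L^{2}(\R)}\leq C\|f\|_{L^{2}}$.
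\end{lemma}
\begin{proof}
A dyadic decomposition in $\rho$ gives
\begin{equation}\label{frac}
\int_{0}^{x}\rho^{-1/2}f(x\pm\rho)\,d\rho\leq C\sqrt x\,Mf(x)\leq C\sqrt x\,g(x).
\end{equation}
Consider the ray $(x-\rho,\rho)$. There, $\Gamma\leq C\rho\,g(x)$, so the first term of $\overline H$ is at most $C(\rho x)^{-1/2}g(x)$. The second term vanishes unless $x-\rho\geq\frac23x$, so \eqref{frac} applies to it. This proves the first claim.

Now consider the ray $(s+\rho,\rho)$. If $s>0$, the part $\rho\leq s$ contributes at most $Cg(s)$ to $h(s)$, by $\Gamma\leq C\rho\,g(s)$ and \eqref{frac}. If $s<0$, the part $\rho\leq|s|$ contributes at most $Cg(|s|)$, by evenness and the first claim. For $\rho>|s|$, the second term of $\overline H$ vanishes. With $x=s+2\rho\in[\rho,3\rho]$, the first term is at most $Cg(x)/x$. Therefore
$$h(s)\leq Cg(|s|)+C\int_{|s|}^{\infty}\frac{g(x)}{x}dx ,$$
and Hardy's inequality finishes the proof.
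\end{proof}

By \eqref{char}, \eqref{west} and \eqref{Gamma}, we obtain, for $t\geq0$,
\begin{equation}\label{dom}
|\phi_{+}|+r^{-1/2}|w|\leq Cg(t+r),\qquad|\phi_{-}|\leq Ch(t-r).
\end{equation}
Moreover,
\begin{equation}\label{convert}
2r^{1/2}w_{t}=\phi_{+}-\phi_{-},\qquad2r^{1/2}w_{r}=\phi_{+}+\phi_{-}-r^{-1/2}w .
\end{equation}
Dominated convergence in the variables $t+r$ and $t-r$, and the continuity of translation in $L^{2}$, now give
\begin{equation}\label{wenergy}
(w,w_{t})\in C^{0}\big([0,\infty);\dot H^{1}_{e}\times L^{2}(rdr)\big),\qquad\sup_{t\geq0}E(w,w_{t})\leq C\|f\|_{L^{2}}^{2} .
\end{equation}

\subsection{The decomposition}
Let $\lambda$ be as in Theorem \ref{main}. Take $J=[T,\infty)$ and $f=\one_{J}t^{1/2}m$. By \eqref{lamglob}, $\lambda(t)=o(t)$, and \eqref{small} holds if $T$ is large. Take $\eta$ smooth and equal to $1$ for $t\geq T_{0}:=2T$. By Lemma \ref{smooth} and \eqref{wenergy}, $u=U+w$ is a smooth finite energy solution to \eqref{wm} for $t\geq T_{0}$, with $\partial_{r}u(t,0)=2/\lambda(t)$.

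Let $\Psi(s)=\int_{0}^{\infty}H(s+\rho,\rho)d\rho$, so that $|\Psi|\leq Ch$. As $t\to\infty$, \eqref{dom} shows that $\phi_{+}$ and $r^{-1/2}w$ tend to zero in $L^{2}(dr)$. By \eqref{char} and dominated convergence, so does $\phi_{-}-\Psi(t-r)$. By \eqref{convert}, $w$ satisfies \eqref{rad}. Let $v$ be the solution to \eqref{lin} associated to $\Psi$. Then $E(w-v,\partial_{t}(w-v))\to0$. Since
\begin{equation}\label{ve}
\big(v_{e},\partial_{t}(u-v)\big)=\big(U-\Ql,\partial_{t}U\big)+\big(w-v,\partial_{t}(w-v)\big),
\end{equation}
the estimates \eqref{Uenergy} and \eqref{lamglob} give \eqref{decomp}.

\subsection{Regularity of the radiation}
Fix $S>0$. If $R$ is large, then on the strip $\{|t-r|\leq S,\ r\geq R\}$ we have $U=\pi$ and $\eta=1$, so
$$H=r^{-3/2}\big(\tfrac12\sin(2w)-\tfrac14w\big).$$
The function $w$ is bounded, by \eqref{west} and \eqref{Gamma}. Let $\partial_{-}=\partial_{r}-\partial_{t}$ and $j\geq0$, and suppose that $\partial_{-}^{i}\phi$ is bounded on the strip for $1\leq i\leq j$. Then
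$$(\partial_{r}+\partial_{t})\partial_{-}^{j+1}\phi=\partial_{-}^{j}H=O(r^{-3/2}).$$
So $\partial_{-}^{j+1}\phi$ is bounded on the strip, and converges uniformly in $t-r$ as $t+r\to\infty$. By induction, $\Psi$ is smooth.

By the Hankel transform, $v=\int_{\R}e^{it\xi}J_{1}(r\xi)\beta(\xi)d\xi$ with $|\xi|^{1/2}\beta\in L^{2}$. Poisson's integral for the Bessel function $J_{1}$ gives
$$v(t,r)=\frac r\pi\int_{0}^{\pi}A(t+r\cos(\vartheta))\sin^{2}(\vartheta)\,d\vartheta,\qquad A(t)=\int_{\R}e^{it\xi}\xi\beta(\xi)\,d\xi .$$
The asymptotics of $J_{1}$ at infinity show that, on each half-line, the Fourier transform $\widehat\Psi$ is a non-zero constant times $|\xi|^{1/2}\beta$. Thus $\widehat A=c_{\pm}|\xi|^{1/2}\widehat\Psi$ for $\pm\xi>0$. So $A$ is the convolution of $\Psi\in L^{2}\cap C^{\infty}$ with a homogeneous distribution of degree $-\frac32$. This distribution is smooth away from $0$, with all derivatives square integrable at infinity. Hence $A$ and $v$ are smooth.

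\subsection{The estimate on $v_{e}$}
We now prove \eqref{rate}, allowing constants to depend on $\lambda$ and $\gamma$. Since $p_{2}<3$, we can choose $q\in(1,2)$ with
$$d:=\tfrac1q-\tfrac12>\tfrac{p_{2}}{6}.$$
Take $T$ so large that the assumptions on $\gamma$ hold for $t\geq T/4$. The values of $\gamma$ at comparable times are comparable. So \eqref{lamglob} gives $\|f\|_{L^{2}(\tau/2,\infty)}^{2}\leq C\gamma(\tau)$ for $\tau\geq T$, and the first term on the right of \eqref{ve} has energy at most $C\gamma(t)$. For the second term, the energy inequality from $t=\infty$ gives
$$E\big(w-v,\partial_{t}(w-v)\big)^{1/2}(t)\leq C\int_{t}^{\infty}\|F+N(w)\|_{L^{2}(rdr)}\,ds .$$
Since $\gamma(2^{j}t)\leq2^{-jp_{1}}\gamma(t)$, it suffices to bound the integral over $[\tau,2\tau]$ by $C\gamma(\tau)^{1/2}$, for $\tau\geq T_{0}$. By \eqref{Ndef}, $|N(w)|\leq Cr^{-2}(\sin^{2}(U)|w|+|w|^{3})$, so there are three terms.

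\medskip\noindent\textbf{The term $F$.} By \eqref{Fest}, $\|F\|_{L^{2}(rdr)}\leq Cm$. Also, $\int_{\tau}^{2\tau}m\leq\|f\|_{L^{2}(\tau,\infty)}\leq C\gamma(\tau)^{1/2}$.

\medskip\noindent\textbf{The linear term.} It is supported in $r\leq\frac s2$. There, for $s\geq\tau$, the value $w(s,r)$ is unchanged if $\eta$ and $f$ are multiplied by $\one_{[\tau/2,\infty)}$. Let $g_{\tau}$ be the majorant \eqref{A1} of $f\one_{[\tau/2,\infty)}$. Then Proposition \ref{fixed} gives $|w(s,r)|\leq Crs^{-1/2}g_{\tau}(s)$ in this region. The $L^{2}(rdr)$ norm of $r\lambda^{2}(r^{2}+\lambda^{2})^{-2}$ is a finite constant. So this term contributes at most $C\|g_{\tau}\|_{L^{2}}\leq C\gamma(\tau)^{1/2}$.

\medskip\noindent\textbf{The cubic term.} Let $\sigma(s)=\|g\|_{L^{2}(s,\infty)}$. By \eqref{west}, \eqref{Gamma} and \eqref{dom},
$$\frac{|w(s,r)|}{r}\leq\frac{Cg(s)}{\sqrt s},\qquad|w(s,r)|\leq C\sqrt r\inf_{[s,s+r]}g\leq C\sigma(s),\qquad\int_{0}^{\infty}w^{2}\frac{dr}{r}\leq C\sigma(s)^{2}.$$
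Hence $\|r^{-2}w^{3}\|_{L^{2}(rdr)}\leq Cs^{-1/2}g(s)\sigma(s)^{2}$, and this term contributes at most $C\sigma(\tau)^{3}$. For a.e.\ $x\geq\tau$, we have $g(x)^{q}\leq g_{\tau}(x)^{q}+\frac2x\int_{0}^{\tau/2}f^{q}$. Using H\"older's inequality on dyadic intervals, we get
$$\sigma(\tau)\leq C\gamma(\tau)^{1/2}+C\tau^{-d}\|f\|_{L^{q}(0,\tau)}\leq C\sum_{j\geq0,\ 2^{-j}\tau\geq T}2^{-jd}\,\gamma(2^{-j}\tau)^{1/2} .$$
Since $\gamma$ is bounded, $\gamma(2^{-j}\tau)^{1/2}\leq C\gamma(2^{-j}\tau)^{1/6}\leq C2^{jp_{2}/6}\gamma(\tau)^{1/6}$. By the choice of $q$, we conclude that $\sigma(\tau)^{3}\leq C\gamma(\tau)^{1/2}$. This completes the proof of Theorem \ref{main}. \qed

\section{The necessary condition on $\lambda$}
\begin{proposition}\label{nec}
Let $\psi$ be a finite energy solution to \eqref{wm} on $[t_{1},t_{2}]\subset(0,\infty)$, with $E_{\mathrm{WM}}(\psi,\psi_{t})\leq E_{0}$. Suppose that $|\psi|\leq\frac\pi4$ for $\frac t2\leq r\leq2t_{2}$. Let $R(t)$ be the supremum of the $r\in(0,t]$ with $|\psi(t,r)|\geq\frac\pi3$, or $0$ if there are none. Then
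$$\sum_{\tau}\ \sup_{\tau\leq t\leq2\tau}\frac{R(t)^{2}}{t^{2}}\leq C(E_{0}),$$
where $\tau$ runs over the powers of two with $[\frac\tau2,200\tau]\subset[t_{1},t_{2}]$.
\end{proposition}

All computations in the proof take place in $\{r>0\}$. There, $r^{1/2}\psi$ solves a one-dimensional wave equation with continuous right-hand side. By d'Alembert's formula, it is locally the sum of an $H^{1}$ function of $t+r$, an $H^{1}$ function of $t-r$, and a $C^{1}$ function. So its first derivatives have $L^{2}$ traces on non-characteristic segments, and the integrated identities and inequalities below follow by mollification.

\subsection{Estimates on a timelike line}
Let $c=\frac{99}{100}$ and $\psi_{\pm}=r(\psi_{t}\pm\psi_{r})$. For functions restricted to the line $r=ct$, let $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ be the norm and inner product of $L^{2}([t_{1},t_{2}],\frac{dt}{t})$.

\begin{lemma}\label{line}
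We have $\|\psi\|+\|\psi_{+}\|+\|\psi_{-}\|\leq C(E_{0})$.
\end{lemma}
\begin{proof}
Constants in this proof depend on $E_{0}$. The local conservation of energy gives
$$\frac{d}{dt}\int_{ct}^{\infty}\Big(\psi_{t}^{2}+\psi_{r}^{2}+\frac{\sin^{2}(\psi)}{r^{2}}\Big)r\,dr=-\frac{(1+c)\psi_{+}^{2}-(1-c)\psi_{-}^{2}+2c\sin^{2}(\psi)}{2r}\Big|_{r=ct} .$$
Therefore
\begin{equation}\label{id1}
\tfrac1{100}\|\psi_{-}\|^{2}\leq2\|\psi_{+}\|^{2}+2\|\psi\|^{2}+C .
\end{equation}

Next we use the multiplier with $p=0$ in the $r^{p}$ method of \cite{dr}. Let
$$X=(\partial_{t}+\partial_{r})(r^{1/2}\psi)=r^{-1/2}\big(\psi_{+}+\tfrac12\psi\big),\qquad V(\psi)=\sin^{2}(\psi)-\tfrac14\psi^{2}.$$
Equation \eqref{wm} reads $(\partial_{t}-\partial_{r})X=-\frac12r^{-3/2}V'(\psi)$, so
$$(\partial_{t}-\partial_{r})X^{2}+(\partial_{t}+\partial_{r})\frac{V(\psi)}{r}=-\frac{2V(\psi)+\psi V'(\psi)}{2r^{2}} .$$
For $|\psi|\leq\frac\pi4$, we have $0\leq V\leq\psi^{2}\leq C\sin^{2}(\psi)$ and $\psi V'\geq0$. Integrate over $\{t_{1}\leq t\leq t_{2},\ ct\leq r\leq2t_{2}-t\}$. The terms on the top and outer boundaries are non-negative, and the term at $t=t_{1}$ is bounded by the energy. We get
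$$\int_{t_{1}}^{t_{2}}\Big((1+c)X^{2}-(1-c)\frac Vr\Big)\Big|_{r=ct}dt\leq C ,$$
and hence
\begin{equation}\label{id2}
\|\psi_{+}+\tfrac12\psi\|\leq\tfrac1{10}\|\psi\|+C .
\end{equation}
Thus $\|\psi_{+}\|\leq\frac35\|\psi\|+C$, and \eqref{id1} gives $\|\psi_{-}\|\leq20\|\psi\|+C$.

Finally,
\begin{equation}\label{id3}
2ct\frac{d}{dt}\psi(t,ct)=(1+c)\psi_{+}+(1-c)\psi_{-} .
\end{equation}
Multiply by $\psi/t$ and integrate. Since $\psi$ is bounded on the line, $|\langle\psi,\psi_{+}\rangle|\leq\frac1{100}\|\psi\|\|\psi_{-}\|+C$. Together with \eqref{id2}, this gives
$$\tfrac12\|\psi\|^{2}=\langle\psi,\psi_{+}+\tfrac12\psi\rangle-\langle\psi,\psi_{+}\rangle\leq\big(\tfrac1{10}+\tfrac15\big)\|\psi\|^{2}+C\|\psi\|+C .$$
So $\|\psi\|\leq C$, and the lemma follows.
\end{proof}

\subsection{Propagation towards the axis}
\begin{proof}[Proof of Proposition \ref{nec}]
Fix $\tau$ as in the statement, and let
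$$\alpha^{2}=\int_{\tau/2}^{200\tau}\big(\psi^{2}+\psi_{+}^{2}+\psi_{-}^{2}\big)(t,ct)\,\frac{dt}{t},\qquad\alpha\geq0 .$$
By Lemma \ref{line} and the bounded overlap of these intervals, it suffices to show that $R(t)\leq C\alpha\tau$ for $t\in[\tau,2\tau]$. Consider
$$D=\{(t,r):\ 0<r\leq198\tau,\ t\in I_{r}\},\qquad I_{r}=\big[\max(\tau-r,\tfrac rc),\,2\tau+r\big].$$
This region is bounded by the axis, two characteristics, and a segment $\ell$ of the line $r=ct$. It contains all $(t,r)$ with $\tau\leq t\leq2\tau$ and $0<r\leq ct$. By \eqref{id3} and Sobolev embedding, $|\psi|\leq C\alpha$ on $\ell$.

Suppose that $r_{0}>0$ and that $|\psi|\leq\frac\pi2$ on $D\cap\{r\geq r_{0}\}$. We use the Bogomol'nyi variable $B=\psi_{r}+\frac{\sin(\psi)}{r}$; compare \cite{rs}. It satisfies
$$B_{t}=\psi_{tr}+\frac{\cos(\psi)}{r}\psi_{t},\qquad\psi_{tt}=B_{r}+\frac{1-\cos(\psi)}{r}B .$$
Therefore, on $D\cap\{r\geq r_{0}\}$,
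$$\partial_{r}\big(r^{2}(\psi_{t}^{2}+B^{2})\big)-\partial_{t}\big(2r^{2}\psi_{t}B\big)=2r\big((1-\cos(\psi))\psi_{t}^{2}+\cos(\psi)B^{2}\big)\geq0 .$$
Integrate over the part of $D$ beyond a given radius $r\geq r_{0}$. The characteristic sides contribute terms $r^{2}(\psi_{t}\pm B)^{2}$ with a favorable sign, so
$$\int_{I_{r}}r^{2}(\psi_{t}^{2}+B^{2})\,dt\leq C\int_{\ell}r^{2}(\psi_{t}^{2}+B^{2})\,dt\leq C\alpha^{2}\tau .$$

Now let $\mu=r\tan(\psi/2)$, the local length scale used in the numerical work \cite{ls}. Then $(\mu_{t},\mu_{r})=\frac r2\sec^{2}(\psi/2)\,(\psi_{t},B)$, so
\begin{equation}\label{mu}
\int_{I_{r}}(\mu_{t}^{2}+\mu_{r}^{2})\,dt\leq C\alpha^{2}\tau,\qquad r\geq r_{0}.
\end{equation}
In particular, the oscillation of $\mu$ on $I_{r}$ is at most $C\alpha\tau$. Let $r_{*}=\frac{c\tau}{1+c}$. If $r\geq r_{*}$, then $I_{r}$ has an endpoint on $\ell$, so $|\mu|\leq C\alpha\tau$ on $I_{r}$. If $r_{0}\leq r\leq r_{*}$, then $I_{r}\supset[\tau,2\tau]$. By \eqref{mu}, the mean of $\mu$ over $[\tau,2\tau]$ has $r$-derivative at most $C\alpha$ in absolute value. Integrating from $r_{*}$, we again get $|\mu|\leq C\alpha\tau$ on $I_{r}$. Thus, for an absolute constant $C_{2}$,
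\begin{equation}\label{boot}
|\tan(\psi/2)|\leq\frac{C_{2}\alpha\tau}{r}\qquad\text{on }D\cap\{r\geq r_{0}\}.
\end{equation}

Our assumption on $r_{0}$ holds when $r_{0}$ is close to $198\tau$, because $|\psi|\leq\frac\pi4$ on $\ell$. If $r_{0}>C_{2}\alpha\tau$, then \eqref{boot} improves it to $|\psi|<\frac\pi2$. By continuity, the assumption and \eqref{boot} hold for all $r_{0}>C_{2}\alpha\tau$. Since $\tan(\frac\pi6)>\frac12$, we have $|\psi|<\frac\pi3$ on $D\cap\{r>2C_{2}\alpha\tau\}$. Also, $|\psi|\leq\frac\pi4$ for $ct\leq r\leq t$. Hence $R(t)\leq2C_{2}\alpha\tau$ for $t\in[\tau,2\tau]$.
\end{proof}

\subsection{Proofs of Theorem \ref{obstruction} and Corollary \ref{iff}}
\begin{proof}[Proof of Theorem \ref{obstruction}]
The function $\psi=\pi-u$ solves \eqref{wm}, and has bounded energy by \eqref{decomp}. By \eqref{decomp}, \eqref{rad} and \eqref{sob},
$$\lim_{t\to\infty}\ \sup_{r>0}\big|\psi(t,r)-2\arctan(\lambda(t)/r)\big|=0 .$$
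Since $\lambda(t)=o(t)$, there is $t_{1}$ such that, for $t\geq t_{1}$, we have $|\psi|\leq\frac\pi4$ on $\{r\geq\frac t2\}$ and $R(t)\geq\lambda(t)$. Apply Proposition \ref{nec}, and let $t_{2}\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{iff}]
Necessity follows from Theorem \ref{obstruction}. Conversely, assume $\int_{1}^{\infty}\lambda^{2}t^{-3}dt<\infty$. By Theorem \ref{main}, it suffices to show that $t(\lambda'')^{2}L^{2}$ is integrable. All statements below are for large $t$.

The function $\lambda''$ has a fixed sign. So $\lambda'$ has a limit in $[-\infty,\infty]$, which is also the limit of $\lambda/t$ and must therefore be $0$. It follows that $\lambda''$ is integrable and that $|\lambda''|$ and $|\lambda'|$ are non-increasing. Hence
\begin{equation}\label{mono}
\tfrac18t^{2}|\lambda''(t)|\leq\tfrac14t\,|\lambda'(\tfrac t2)|\leq|\lambda(\tfrac t2)-\lambda(\tfrac t4)| .
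\end{equation}
If $\lambda''\leq0$, then $\lambda$ is non-decreasing, and \eqref{mono} gives $t|\lambda''|L^{2}\leq8\frac\lambda tL^{2}\leq C$. So $t(\lambda'')^{2}L^{2}\leq C|\lambda''|$, which is integrable.

If $\lambda''\geq0$, then $\lambda$ is non-increasing, and \eqref{mono} gives $\lambda''\leq Ct^{-2}$. Moreover,
$$\lambda'(t)^{2}=2\int_{t}^{\infty}|\lambda'|\lambda''\leq2\lambda(t)\lambda''(t)\leq\lambda(t).$$
Wherever $\lambda''\neq0$, we have $\lambda'\neq0$, and so $L\leq C(\log(t)+|\log|\lambda'||)$. Hence $t(\lambda'')^{2}L^{2}\leq C\lambda''(1+\log^{2}|\lambda'|)$. This is integrable, by the substitution $x=|\lambda'(t)|$.
\end{proof}

\appendix
\section{Proof of Theorem \ref{finite}}
\noindent\textbf{Part (a).} Summing \eqref{lamloc} over $\tau=2^{-j}t$, $j\geq1$, and arguing as for \eqref{lamglob}, we get
\begin{equation}\label{lamzero}
\frac{\lambda(t)^{2}}{t^{2}}+\lambda'(t)^{2}L(t)+\int_{0}^{t}s\,m(s)^{2}ds\leq C\,\I((0,2t]),\qquad t\leq\tfrac12 .
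\end{equation}
So \eqref{small} holds with $J=(0,T]$ and $f=\one_{J}t^{1/2}m$, if $T$ is small. Let $T_{0}=T/4$, $\eta(t)=\chi(t/T)$, and $\eta_{n}(t)=\eta(t)(1-\chi(2^{n}t))$. Let $w^{n}$ be the smooth solution given by Proposition \ref{fixed} and Lemma \ref{smooth} with the cutoff $\eta_{n}$. Define $\phi^{n}$ and $H^{n}$ as in Section 6.

The bounds \eqref{dom} and $|H^{n}|\leq C\overline H$ hold with the same $g,h,\overline H$ for all $n$. By \eqref{dom}, the functions $\phi^{n}$, which vanish on the axis, are uniformly $\frac12$-H\"older continuous. So a subsequence converges locally uniformly, to a limit $\phi=r^{1/2}w$. Then $H^{n}$ converges pointwise for $t\neq0$, and $w$ solves \eqref{weq} in the sense of distributions for $t,r>0$.

By Lemma \ref{energy} and dominated convergence, \eqref{char} and \eqref{dom} hold for $\phi$ along almost every characteristic. In particular, $\phi_{+}$ and $\phi_{-}$ are continuous along almost every incoming and outgoing characteristic, respectively. So \eqref{wenergy} holds for $w$, by the same argument as before. By the last assertion of Proposition \ref{fixed}, $w=w^{n}$ on $\{t-r\geq2^{-n}\}$.

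Thus $u=U+w$ is a finite energy solution on $(0,T_{0}]$. It is smooth for $r<t$, and $\partial_{r}u(t,0)=2/\lambda(t)$. By \eqref{Uenergy}, \eqref{lamzero} and \eqref{wenergy}, it blows up at $t=0$ with length scale $\lambda$, with $(u_{0}^{*},u_{1}^{*})=(0,w_{t}(0))$.

\medskip\noindent\textbf{Part (b).} By \eqref{sob}, $u-\Ql-u_{0}^{*}\to0$ uniformly as $t\to0$. Also, $u_{0}^{*}\in\dot H^{1}_{e}$ tends to $0$ as $r\to0$. So, if $t_{2}$ is small, then $\psi=\pi-u$ satisfies the hypotheses of Proposition \ref{nec} for every $t_{1}\in(0,t_{2})$, and $R(t)\geq\lambda(t)$ for $t\leq t_{2}$. Let $t_{1}\to0$.

\medskip\noindent\textbf{Part (c).} By (a) and (b), it suffices to show that $\int_{0}^{1}\lambda^{2}t^{-3}dt<\infty$ implies that $t(\lambda'')^{2}L^{2}$ is integrable. We work near $0$, where $\lambda''$ has a fixed sign. Then $\lambda$ and $\lambda'$ have limits at $0$, and both must vanish. Since $\lambda>0$, it follows that $\lambda''$ is non-negative and integrable, and that $\lambda'>0$.

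If $\lambda''$ is non-increasing, then $\lambda\geq\frac12t^{2}\lambda''$. So $t\lambda''L^{2}\leq2\frac\lambda tL^{2}\leq C$, which suffices. If $\lambda''$ is non-decreasing, then it is bounded, and $(\lambda')^{2}=2\int_{0}^{t}\lambda'\lambda''\leq C\lambda$. So $t(\lambda'')^{2}L^{2}\leq C\lambda''(1+\log^{2}(\lambda'))$, which is integrable. \qed

\end{document}
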